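# Quantum Cryptography from No-Signalling Alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Device-independent cryptography removes the need to trust quantum hardware. In its strongest form it also removes the need to trust quantum theory. This has long been possible for key distribution, but has remained open for tasks between mistrustful parties. We show that every finite quantum protocol with classical inputs and outputs, among any number of parties, can be carried out by classical parties who hold three untrusted devices each. The honest devices are quantum. An adversary who supplies the devices, corrupts any proper subset of the parties and is limited only by no-signalling can be simulated, with arbitrarily small error, by a quantum adversary against the original protocol who may abort at the start. In particular, no-signalling suffices for weak coin flipping with arbitrarily small bias, for strong coin flipping at Kitaev's bound, and for bit commitment with the best security achievable with trusted devices.

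## 1 Introduction

A security proof for a quantum protocol normally makes two physical assumptions. The first is that the devices of an honest party perform the operations that the protocol prescribes. The second is that the adversary obeys quantum theory. Barrett, Hardy and Kent [12] showed that key distribution needs neither. It is enough that isolated devices cannot signal to one another.

Mistrustful tasks such as coin flipping and bit commitment are harder to treat in this way, because an honest party cannot rely on a partner to help test the devices. Their optimal protocols also use long sequences of coherent operations, and not just measurements on entangled pairs. Three questions have remained open.

1. Is there a quantum bit commitment protocol with nontrivial security against dishonest parties limited only by no-signalling? This was asked by Silman et al. [25].
2. Does every task in mistrustful quantum cryptography have a device-independent version? This was asked by Aharon, Massar, Pironio and Silman [3].
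3. Can device-independent coin flipping and oblivious transfer match the security achievable with trusted devices? This was asked by Arora, Kolhe, Leichtle and Singh [7].

The last two questions were posed for quantum adversaries. We answer all three affirmatively for no-signalling adversaries, for finite protocols with classical inputs and outputs and without relativistic constraints. The answer is a compiler that works for any such protocol and any number of parties. It is an existence result: we give no bound on the size of the compiled protocol.

The idea is to force the devices to obey quantum theory. By Gleason's theorem, they do so if the probability that they assign to a projector is independent of the measurement in which it occurs. One can test this by asking a second device about the same projector and comparing the answers. However, honest devices pass that test only if they are maximally entangled with each other, which leaves no entanglement for the protocol. We remove this obstacle with a third device. One device holds the quantum system after a random rotation, and the other two hold coherent copies of the rotation. Together, these two can determine the value of a projector without touching the system.

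#### Related Work

With trusted devices, Mochon [23] proved that weak coin flipping is possible with arbitrarily small bias; see also [5]. Chailloux and Kerenidis used this to approach Kitaev's bound $1/\sqrt2-1/2\approx0.207$ on the bias of strong coin flipping [15], and the optimal cheating probability $\approx0.739$ for bit commitment [16].

The first device-independent protocols for these tasks are due to Silman et al. [25]. Their coin flip has bias about $0.3366$, and their commitment has cheating probabilities $0.854$ and $0.75$. They note that a no-signalling adversary breaks the commitment completely. Arora, Sikora and Van Himbeeck [8] lowered the weak bias to about $0.29$ under two continuity conjectures. The best unconditional bounds that we know are $0.300$ for weak and $0.3328$ for strong coin flipping [7]. All of these results assume a quantum adversary.

Commitments secure against no-signalling adversaries are known if the honest parties have post-quantum boxes [3], or if they have separated agents under relativistic constraints [2]. We need neither. General compilers are known against quantum adversaries. Reichardt, Unger and Vazirani [24] command two untrusted quantum devices classically. Arqand, Kundu and Tan [9] compile a class of protocols based on trusted state preparation, with constant rate and constant noise tolerance. Our compiler has neither of these two efficiency properties, but it covers arbitrary protocols and stronger adversaries.

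Our proof uses several known ideas. Perfect correlations and no-signalling imply noncontextuality. This goes back to Heywood and Redhead [20] and Stairs [26], and was used for key distribution in [21]. Spreading one system over several isolated devices also appears in broadcast nonlocality [14]. Our encoding is a finite version of the covariant code with two reference frames of Hayden, Nezami, Popescu and Salton [19]. The multipartite form of Gleason's theorem is from Wallach [27], and its consequences for correlations are studied in [1, 10]. Those works assume that each party is locally quantum, whereas we have to enforce it. Testing devices until a random time and then using them once is the method of Barrett, Colbeck and Kent [11].

#### Main Contributions

- **A test for quantum behaviour.** We give a test on three devices that enforces noncontextuality against any no-signalling adversary. Quantum devices pass it with probability arbitrarily close to one while encoding an arbitrary state, which may be entangled with other parties (Lemmas 8 and 9).
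- **A compiler.** Every finite quantum protocol has a device-independent version in which every no-signalling adversary is simulated by a quantum adversary against the original protocol (Theorem 15).
- **Optimal mistrustful primitives.** We obtain weak coin flipping with bias $\varepsilon$, strong coin flipping with bias $1/\sqrt2-1/2+\varepsilon$, and bit commitment with cheating probabilities approaching $\approx0.739$ (Section 5).

#### Structure

Section 2 collects the background. Section 3 defines both kinds of protocol and puts quantum protocols into a normal form. Section 4 constructs the compiler and proves it secure. Section 5 applies it, and Section 6 concludes. Three longer proofs are in Appendix A.

## 2 Preliminaries

### 2.1 Measurements and Questions

All Hilbert spaces are complex and finite-dimensional, and $\|\cdot\|$ is the operator norm. We write $\mathbf P_d$ for the set of orthogonal projectors on $\mathbb C^d$. The projector onto the EPR state $(|00\rangle+|11\rangle)/\sqrt2$ is denoted by $\Phi$. It satisfies $\operatorname{tr}(\Phi(X\otimes Y^{\mathsf T}))=\frac12\operatorname{tr}(XY)$.

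Fix a finite alphabet $\Sigma$. A *measurement* is a family $M=(M^a)_{a\in\Sigma}$ of projectors that sum to $I$. Some of them may be zero. A *context* is a sequence $C=(M_1,\dots,M_k)$ of pairwise commuting measurements. For $a\in\Sigma^k$ we put $C^a=M_1^{a_1}\cdots M_k^{a_k}$.

A *question* is a pair $q=(C,J)$ with $J\subseteq\Sigma^k$. Its projector is $P_q=\sum_{a\in J}C^a$, which commutes with every measurement in $C$. Different questions can have the same projector.

**Theorem 1** (Gleason [18]). *Let $d\ge3$. If $f:\mathbf P_d\to[0,\infty)$ satisfies $f(P+P')=f(P)+f(P')$ whenever $PP'=0$, then $f(P)=\operatorname{tr}(\rho P)$ for some $\rho\ge0$.*

### 2.2 No-Signalling Devices

Consider finitely many devices. Each can be used a bounded number of times in sequence, with an input and an output from finite sets at each use.

**Definition 2.** A *behaviour* is a conditional distribution of all outputs given all inputs. It is *no-signalling* if, for every device $\mathsf D$ and every $k\ge0$, summing over the outputs of $\mathsf D$ after its $k$-th use gives a result that is independent of the inputs of $\mathsf D$ after its $k$-th use.

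A device may therefore remember its own earlier inputs. If we choose an initial segment of the uses of each device, the outputs in these segments have a well-defined marginal that depends only on the inputs in these segments.

An *experiment* is a classical randomised procedure that uses the devices adaptively. Its *record* lists its coins and all inputs and outputs. We need three elementary facts.

- **(N1)** The probability of a record is the probability of its coins times the marginal probability of its outputs given its inputs. The order in which different devices were used plays no role.
- **(N2)** Conditioned on a record, the remaining uses again have a no-signalling behaviour.
- **(N3)** Suppose that the use of some set of devices does not depend on the outputs of the other devices. Then the distribution of the inputs and outputs of this set does not depend on how, or whether, the other devices are used.

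Fact (N1) is the chain rule, and (N2) is immediate from the definition. Fact (N3) follows by summing over the outputs of the other devices in reverse order of time.

## 3 Protocols with Trusted and Untrusted Devices

There are $n\ge2$ parties. They share a public *board*, that is, an authenticated classical broadcast channel. For two parties this is an ordinary classical channel. A missing or malformed post is read as a fixed default symbol.

### 3.1 Quantum Protocols

**Definition 3.** A *quantum protocol* $\Pi$ has $T\ge1$ rounds. Party $i$ has an input $x_i$ from a finite set and a finite-dimensional memory. In round $t$, a fixed party $u_t$ applies a quantum instrument that depends on its input and on the board. It posts the outcome, which lies in a finite set $\Lambda$, and sends $m\ge1$ qubits to a fixed party $v_t\ne u_t$ over a private authenticated quantum channel. At the end, each party $i$ makes a measurement that depends on its input and on the board, and outputs the result $y_i$.

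Any protocol with boundedly many messages of bounded dimension takes this form after padding with dummy messages.

Let $H$ be a nonempty set of honest parties. A *quantum adversary* replaces all other parties by one quantum machine, which also reads the board.

Some security definitions give the adversary a challenge during the protocol, or ask it for a guess. We therefore fix a finite alphabet $\Gamma$ and add a *referee*. After round $t$, the referee hands the adversary a symbol $c_t\in\Gamma$ and receives a symbol $z_t\in\Gamma$. We also allow the adversary to abort before the first round, in which case the result of the whole execution is $\bot$.

The *outcome* of an attack is the family $p(\cdot\mid x,c)$ of distributions of the result. Here $x=(x_i)_{i\in H}$, and the result is either $\bot$ or $(y,z)$ with $y=(y_i)_{i\in H}$. Let $\mathcal Q_H$ be the convex set of outcomes of quantum adversaries. We compare outcomes, and more generally real arrays of the same shape, by

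$$\operatorname{dist}(p,p')=\max_{x,c}\ \tfrac12\,\big\|p(\cdot\mid x,c)-p'(\cdot\mid x,c)\big\|_1 .$$

### 3.2 Device Protocols

**Definition 4.** A *device protocol* consists of a bounded number of *sessions*. The parties are classical, have private randomness, and communicate only on the board. In each session, party $i$ holds three devices $\mathsf F_i,\mathsf G_i,\mathsf S_i$.

A *no-signalling adversary* assigns to each record of the earlier sessions a no-signalling behaviour for the next session. This behaviour covers the devices of the honest parties and one further device $\mathsf E$. Each honest post and each challenge is given to $\mathsf E$ as an input. The posts of the corrupt parties and the answers to the referee are outputs of $\mathsf E$.

The device $\mathsf E$ stands for the corrupt parties together with everything they hold. Between sessions, the adversary may learn all earlier inputs and outputs of the honest devices, and may replace the devices. By (N2), this includes three devices with memory that are reused in all sessions. It also includes every quantum adversary, of any dimension.

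As usual, an honest party's devices are isolated during a session, and stay isolated after the last one. A device sees only its inputs. If devices have clocks, each use must take place at a time that is fixed in advance and does not depend on the purpose of the session, as in [3].

### 3.3 A Normal Form

We first replace quantum communication by teleportation [13]. Put $\Sigma=\Lambda\times\{0,1\}^{2m}$. After enlarging $\Lambda$, we may regard the outputs $y_i$ as symbols of $\Sigma$, with surplus symbols read as a default.

Party $i$ gets the space

$$\mathcal H_i=A_i\otimes\bigotimes_{j\ne i}\big(B_{ij}\otimes B'_{ij}\big)\cong\mathbb C^d .$$

Here $A_i$ is a sufficiently large ancilla, of the same dimension for all $i$. The register $B_{ij}$ has $mT$ qubits, and the *spare* register $B'_{ij}$ has $nmT$ qubits. In particular $d\ge3$. In the initial state $\Omega$, each $A_i$ is in state $|0\rangle$, and each qubit of $B_{ij}B'_{ij}$ forms an EPR pair with the corresponding qubit of $B_{ji}B'_{ji}$.

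In round $t$, party $u_t$ teleports its message through the $t$-th block of $m$ pairs in $B_{u_tv_t}B_{v_tu_t}$. Its post $\tau_t\in\Sigma$ consists of the outcome of its instrument and the teleportation key. The spare registers are not used in these rounds. They are needed in the security proof.

For a set $H$, let $\Omega_H$ be the restriction of $\Omega$ to the registers $A_i$ and $B_{ij}$ with $i,j\in H$. Let

$$B_{\rm out}=\bigotimes_{i\in H,\ j\notin H}B_{ij}.$$

**Definition 5.** A *view* is a sequence $(\tau_1,c_1,z_1,\dots,\tau_T,c_T,z_T)$, abbreviated as $(\tau,c,z)$. The positions of the $c_t$, and of the $\tau_t$ with $u_t\in H$, are *incoming*. The other positions are *outgoing*. Let $\mathcal V$ be the set of prefixes of views, including the empty prefix $\emptyset$.

A family $(\sigma_\pi)_{\pi\in\mathcal V}$ in a vector space is *causal* if every proper prefix $\pi$ satisfies the following:

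- if the next position is incoming, then $\sigma_{\pi b}=\sigma_\pi$ for every symbol $b$;
- if the next position is outgoing, then $\sum_b\sigma_{\pi b}=\sigma_\pi$.

An *assemblage* is a causal family of positive semidefinite operators on $B_{\rm out}$ with $\operatorname{tr}\sigma_\emptyset=1$.

In the Heisenberg picture, all the actions of one party become a single context.

**Lemma 6.** *For each $i$, $x_i$ and $\tau\in\Sigma^T$ there is a context $C_i(x_i,\tau)$ on $\mathcal H_i$, acting trivially on the spare registers. It has one measurement for each round $t$ with $u_t=i$, which depends only on $x_i$ and $\tau_1,\dots,\tau_{t-1}$, followed by one final measurement.*

*Let $q_i(x_i,\tau,y_i)$ be the question whether the outcomes of this context are the posts of party $i$ in $\tau$, followed by $y_i$. Let $Q_i(x_i,\tau,y_i)$ be its projector. Then:*

1. *If all parties are honest, $\Pi$ outputs $y$ with probability $\sum_\tau\operatorname{tr}\big[\Omega\,\bigotimes_iQ_i(x_i,\tau,y_i)\big]$.*
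2. *For every $H$ and every assemblage $\sigma$, the following outcome belongs to $\mathcal Q_H$:*

$$p(y,z\mid x,c)=\sum_\tau\operatorname{tr}\Big[(\Omega_H\otimes\sigma_{(\tau,c,z)})\bigotimes_{i\in H}Q_i(x_i,\tau,y_i)\Big].$$

The proof is in Appendix A.1.

## 4 The Compiler

Fix $\Pi$ and $\Gamma$. We first describe tests for the devices and show that quantum devices can pass them. We then show that any devices that pass them behave almost quantumly. Finally we arrange the tests in sessions.

### 4.1 Asking and Probing

Let $\mathcal K$ be a finite set of questions on $\mathbb C^d$ whose contexts have length at most $T+1$. Let $\mathcal M$ be the set of measurements in these contexts, and $\mathcal P$ the set of projectors of these questions. For $P\in\mathcal P$, let $\mathcal M_P$ consist of the measurements in $\mathcal M$ that commute with $P$. Let $\mathcal L$ be a finite set of *labels*.

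The devices $\mathsf F$ and $\mathsf G$ are each used at most once. They accept the symbol $*$ or a projector in $\mathcal P$, and return a labelling $\ell:\mathcal M\to\mathcal L$ and a sign $\pm1$. The device $\mathsf S$ is used at most $T+1$ times. It accepts a measurement together with a label, and returns a symbol of $\Sigma$.

To *drive* $\mathsf S$ along $C=(M_1,\dots,M_k)$ with a labelling $\ell$ means to give it the inputs $(M_1,\ell(M_1)),\dots,(M_k,\ell(M_k))$. This produces a string $a\in\Sigma^k$. A party has two ways to query its devices.

- To **ask** a question $(C,J)$, it gives $*$ to $\mathsf F$ and drives $\mathsf S$ along $C$ with the labelling returned. The answer is yes if $a\in J$.
- To **probe** a projector $P$, it gives $P$ to both $\mathsf F$ and $\mathsf G$. The answer is yes if their signs differ.

A probe involves no context. The first two tests below force asking and probing to agree, and the other two check the state.

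**Definition 7.** The set $\mathcal T$ consists of the following tests. The first three are included for every party $i$, and the first two for every $q=(C,J)\in\mathcal K$, with $P=P_q$.

- *Label test.* Give $*$ to $\mathsf F_i$ and $P$ to $\mathsf G_i$. The test fails if their labellings differ somewhere on $\mathcal M_P$.
- *Sign test.* Give $P$ to $\mathsf F_i$ and $\mathsf G_i$, and drive $\mathsf S_i$ along $C$ with the labelling of $\mathsf G_i$. The test fails unless the statements "$a\in J$" and "the signs differ" have the same truth value.
- *Ancilla test.* Party $i$ probes $I-|0\rangle\langle0|_{A_i}$. The test fails if the answer is yes.
- *Link test.* Choose parties $i<j$, one of their EPR pairs (spare or not), and one of the six Pauli eigenprojectors $\varphi$. Party $i$ probes $\varphi$ on its qubit of the pair, and party $j$ probes $(I-\varphi)^{\mathsf T}$ on its qubit. The test fails if both answers are yes.

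The *defect* of a behaviour is the sum of the failure probabilities of the tests that involve only parties in $H$.

We call $\mathcal K$ *admissible* if it contains all questions $q_i(x_i,\tau,y_i)$, a question whose set $J$ contains all strings, and a question for each projector in an ancilla or link test. From now on $\mathcal K$ is admissible. Note that $|\mathcal T|$ does not depend on $\mathcal L$.

For $\pi\in\mathcal V$, let $\mathsf E\vdash\pi$ be the event that $\mathsf E$, when given the incoming symbols of $\pi$, returns the outgoing symbols of $\pi$.

**Lemma 8.** *Consider a no-signalling behaviour with defect $\Delta$, questions $q_i\in\mathcal K$ for $i\in H$, and $\pi\in\mathcal V$. The following two probabilities differ by at most $\Delta$:*

- *the probability that every $i\in H$ gets yes when asking $q_i$, and $\mathsf E\vdash\pi$;*
- *the probability that every $i\in H$ gets yes when probing $P_{q_i}$, and $\mathsf E\vdash\pi$.*

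*Proof.* We switch the parties from asking to probing one at a time. Fix $i$, and write $q_i=(C,J)$ and $P=P_{q_i}$. Let $Z$ be an event determined by a fixed experiment on the devices that do not belong to $i$. Consider three experiments for party $i$.

| | input of $\mathsf F_i$ | input of $\mathsf G_i$ | $\mathsf S_i$ is driven along $C$ with the labelling of |
|---|---|---|---|
| (a) | $*$ | $P$ | $\mathsf F_i$ |
| (b) | $*$ | $P$ | $\mathsf G_i$ |
| (c) | $P$ | $P$ | $\mathsf G_i$ |

By (N3), ignoring $\mathsf G_i$ in (a) gives the experiment of asking $q_i$. Likewise, ignoring $\mathsf S_i$ in (c) gives the experiment of probing $P$.

All measurements of $C$ lie in $\mathcal M_P$. So (a) and (b) proceed identically unless the label test fails. Hence their values of $\Pr[a\in J\text{ and }Z]$ differ by at most the failure probability of that test.

In (b) and (c), no other device is used in a way that depends on the output of $\mathsf F_i$. By (N3), $\Pr[a\in J\text{ and }Z]$ is the same in both.

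In (c), the event $a\in J$ coincides with the event that the signs differ, unless the sign test fails.

Switching party $i$ therefore changes the probability by at most the failure probabilities of two of its own tests. Summing over $i\in H$ gives at most $\Delta$. ∎

### 4.2 Honest Devices

Here is the idea of the honest implementation. A state $\psi$ is encoded as a superposition of the vectors $|g\rangle|g\rangle\otimes g\psi$ over unitaries $g$. The three factors go to $\mathsf F$, $\mathsf G$ and $\mathsf S$. The label of $M$ describes $gMg^\dagger$, so it tells $\mathsf S$ what to measure.

On input $P$, the devices $\mathsf F$ and $\mathsf G$ keep the coherence between $g$ and $g(I-2P)$. They can still compute the labels on $\mathcal M_P$, because these are the same for both unitaries. Each also measures the observable that exchanges the two unitaries. The product of the two signs is then the value of $I-2P$ on $\psi$.

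The next lemma makes this finite.

**Lemma 9.** *For every $\mathcal K$ and $\delta>0$ there are a label set $\mathcal L$, a finite set $K$, an isometry $\mathrm{Enc}:\mathbb C^d\to\mathbb C^K\otimes\mathbb C^K\otimes\mathbb C^d$, and quantum devices $\mathsf F,\mathsf G,\mathsf S$ acting on the three factors, with the following properties for every $q\in\mathcal K$.*

1. *Pulled back to $\mathbb C^d$ through $\mathrm{Enc}$, the POVM elements for the answer yes when asking $q$ and when probing $P_q$ are both within $\delta$ of $P_q$ in operator norm.*
2. *On every encoded state, the label test and the sign test for $q$ each fail with probability at most $\delta$.*

The proof is in Appendix A.2.

### 4.3 Correspondence to Quantum Adversaries

We now consider an idealised object that gives a probability for every tuple of projectors.

**Definition 10.** A *table* for $H$ assigns a number $w_\pi(\vec P)\in[0,1]$ to each $\pi\in\mathcal V$ and each $\vec P\in\mathbf P_d^{\,H}$. It is *exact* if it satisfies all of the following linear equations.

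- **(T1)** In each coordinate, $w_\pi(\dots,P+P',\dots)=w_\pi(\dots,P,\dots)+w_\pi(\dots,P',\dots)$ whenever $PP'=0$.
- **(T2)** For each $\vec P$, the family $(w_\pi(\vec P))_{\pi\in\mathcal V}$ is causal.
- **(T3)** $w_\emptyset(I,\dots,I)=1$.
- **(T4)** $w_\emptyset(\vec P)=0$ whenever $\vec P$ consists of the projectors probed in an ancilla or link test within $H$, with $I$ in the other coordinates.

To every table we associate the array

$$p_w(y,z\mid x,c)=\sum_\tau w_{(\tau,c,z)}\big((Q_i(x_i,\tau,y_i))_{i\in H}\big),$$

with value $0$ at $\bot$.

**Lemma 11.** *If $w$ is exact, then $p_w\in\mathcal Q_H$.*

The proof is in Appendix A.3. Gleason's theorem gives operators that are nonnegative on product projectors. This is weaker than being positive semidefinite, and for three or more parties it allows non-quantum correlations [1]. The spare EPR pairs close this gap.

The *run* is the following use of the devices. Each party $i$ gives $*$ to $\mathsf F_i$ and obtains a labelling $\ell_i$. In round $t$, party $i=u_t$ computes from its input and the board the measurement $M$ that Lemma 6 prescribes. It gives $(M,\ell_i(M))$ to $\mathsf S_i$ and posts the result. At the end, each party does the same with its final measurement and outputs the result. The referee acts after each round of the run.

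**Proposition 12.** *For every $\gamma>0$ there are an admissible $\mathcal K$ and an $\eta>0$ with the following property. For every label set, every nonempty $H$, and every no-signalling behaviour with defect at most $\eta$, the outcome of the run has distance less than $\gamma$ from an element of $\mathcal Q_H$.*

*Proof.* **Finitely many equations suffice.** Fix $H$. In the product topology, the tables form a compact space by Tychonoff's theorem. Let $\mathcal O$ be the set of tables $w$ such that $p_w$ has distance less than $\gamma/2$ from an element of $\mathcal Q_H$. This set is open, because $p_w$ depends continuously on finitely many coordinates. By Lemma 11 it contains all exact tables.

Thus every table outside $\mathcal O$ violates one of the equations (T1)–(T4) by more than $1/k$, for some positive integer $k$. For a given equation and a given $k$, this is an open condition. The complement of $\mathcal O$ is compact, so finitely many of these conditions cover it. Hence there are finitely many equations and an $\eta_0>0$ such that every table satisfying those equations up to $\eta_0$ lies in $\mathcal O$.

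Do this for each of the finitely many sets $H$, and take the smallest $\eta_0$.

**Choice of $\mathcal K$.** Choose an admissible $\mathcal K$ that contains a question for every projector in the selected equations. For each selected instance of (T1), also include three questions with projectors $P$, $P'$ and $P+P'$, all on the context that consists of the single measurement $(P,P',I-P-P')$. This is possible because $|\Sigma|\ge3$.

**The table of a behaviour.** Consider a behaviour with defect at most $\eta$. For $\vec P\in\mathcal P^H$, let $w_\pi(\vec P)$ be the probability that every $i\in H$ gets yes when probing $P_i$, and $\mathsf E\vdash\pi$. Set $w_\pi(\vec P)=0$ for all other tuples. We check the selected equations.

- (T2) holds exactly, by no-signalling.
- (T4) holds up to $\eta$, since its left side is at most the failure probability of the corresponding test.
- (T3) holds up to $\eta$. Apply Lemma 8 to the question that accepts all strings.
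- (T1) holds up to $3\eta$. Asking the three questions is one and the same experiment, and the third yes-event is the disjoint union of the first two. So the equation holds exactly for asking, with fixed questions in the other coordinates. Now apply Lemma 8 to each of the three terms.

If $3\eta\le\eta_0$, it follows that $w\in\mathcal O$.

**Comparison with the run.** Fix $x$ and $c$. By (N1), the probability that the run produces $(\tau,y,z)$ equals the probability that every $i\in H$ gets yes when asking $q_i(x_i,\tau,y_i)$, and $\mathsf E\vdash(\tau,c,z)$. Indeed, both are sums of the same marginals over the same inputs and outputs.

By Lemma 8, this probability is within $\eta$ of the corresponding term of $p_w$. So the outcome of the run is within $|\Sigma|^{T+n}|\Gamma|^T\eta$ of $p_w$. Choose $\eta$ so small that this is at most $\gamma/2$. Neither $\mathcal K$ nor $\eta$ depends on the label set. ∎

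### 4.4 Sessions

It remains to make sure that the devices used in the run have a small defect. We adapt the random stopping of [11] to parties who do not trust each other's coins.

**Definition 13.** The device protocol $\Pi'$ has parameters $\theta\in(0,1)$ and $N\in\mathbb N$. It consists of at most $N$ sessions of the following form.

1. The parties make announcements in the order $1,\dots,n$. Each posts "go" with probability $\theta$, and otherwise posts a uniformly random test from $\mathcal T$.
2. As soon as a test is posted, the announcements stop. The parties involved perform the test and post their results. If it fails, everyone aborts. Otherwise the next session begins.
3. If all $n$ parties post "go", they perform the run and the protocol ends.

If $N$ sessions pass without a run, everyone aborts. An abort gives the result $\bot$.

The inputs $x_i$ and the challenges are used only in the run. The corrupt parties can veto sessions, and so can influence which session is used. The next lemma shows that this does not help them to pass off defective devices.

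**Lemma 14.** *For every no-signalling adversary and every $\eta>0$, the probability that a run starts and the behaviour, conditioned on the record so far, has defect greater than $\eta$ is at most*

$$\frac{\theta\,|\mathcal T|}{(1-\theta)\,\eta}.$$

*Proof.* Let $i_0=\min H$. Let $h$ range over the records, in all sessions, that end just before an announcement of $i_0$. Let $h'$ range over the records that end at the start of a run. In both cases no honest device has yet been used in the current session. Write $\Delta(h)$ and $\Delta(h')$ for the defects of the conditioned behaviours.

Given $h$, party $i_0$ posts each test with probability $(1-\theta)/|\mathcal T|$. By (N3), a test within $H$ then fails with the probability counted in $\Delta(h)$, whatever $\mathsf E$ does. A failure ends the protocol, so these failure events are disjoint for different $h$. Therefore

$$\frac{1-\theta}{|\mathcal T|}\sum_h\Pr[h]\,\Delta(h)\le1 .$$

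Each $h'$ extends a unique $h$ of the same session, at which $i_0$ posted "go". That post has probability $\theta$, independently of the devices. The remaining announcements use only $\mathsf E$ and the parties' coins. By (N3), the average of the defect over these announcements is $\Delta(h)$. Keeping only the continuations that lead to a run gives

$$\sum_{h'}\Pr[h']\,\Delta(h')\le\theta\sum_h\Pr[h]\,\Delta(h)\le\frac{\theta\,|\mathcal T|}{1-\theta}.$$

The claim follows from Markov's inequality. ∎

**Theorem 15.** *For every quantum protocol $\Pi$, every finite referee alphabet $\Gamma$ and every $\varepsilon>0$, there is a device protocol $\Pi'$ with three devices per party that has the following properties.*

1. ***Completeness.*** *There are finite-dimensional quantum devices such that, if all parties are honest, the outputs of $\Pi'$ and $\Pi$ are within total variation distance $\varepsilon$ for every input.*
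2. ***Soundness.*** *For every nonempty set $H$ of honest parties and every no-signalling adversary against $\Pi'$, there is a quantum adversary against $\Pi$ such that the two outcomes have distance at most $\varepsilon$.*

*Proof.* We choose the parameters in the following order.

1. Take $\mathcal K$ and $\eta$ from Proposition 12 with $\gamma=\varepsilon/2$. This fixes $\mathcal T$.
2. Choose $\theta$ so that the bound of Lemma 14 is at most $\varepsilon/2$.
3. Choose $N$ with $(1-\theta^n)^N\le\varepsilon/2$.
4. Choose $\delta$ with $(2N+n|\Sigma|^{T+n})\,\delta\le\varepsilon/2$, and take $\mathcal L$ from Lemma 9.

*Completeness.* For each session, prepare a fresh copy of $\Omega$ and encode each $\mathcal H_i$ as in Lemma 9. Ideal projective measurements on $\Omega$ never fail an ancilla or link test. So by Lemma 9, every test fails with probability at most $2\delta$. The probability of an abort is therefore at most $(1-\theta^n)^N+2N\delta$.

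In the run, the probability of each pair $(\tau,y)$ is within $n\delta$ of $\operatorname{tr}[\Omega\bigotimes_iQ_i(x_i,\tau,y_i)]$. By Lemma 6(1), the total error is at most $\varepsilon$.

*Soundness.* The outcome of $\Pi'$ is a mixture of $\bot$ and of the outcomes $p_{h'}$ of the run after the records $h'$. The weights of this mixture do not depend on $x$ or $c$.

If $\Delta(h')\le\eta$, Proposition 12 gives an element of $\mathcal Q_H$ within $\varepsilon/2$ of $p_{h'}$. By Lemma 14, the other records have total weight at most $\varepsilon/2$. For those, choose any element of $\mathcal Q_H$. The mixture of the chosen elements and $\bot$, with the same weights, lies in $\mathcal Q_H$. It is within $\varepsilon$ of the outcome of $\Pi'$. ∎

## 5 Examples

By Theorem 15, an upper bound on the probability of an event in $\Pi$, valid for all quantum adversaries, carries over to $\Pi'$ with an additive loss of $\varepsilon$. An abort at the start counts as a failure of the cheater.

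### 5.1 Coin Flipping

In coin flipping, two honest parties output the same uniformly random bit. In the strong version, a cheater tries to make the honest party output a bit of the cheater's choice. In the weak version, Alice only tries to force $0$ and Bob only tries to force $1$. The *bias* is the largest success probability minus $1/2$. We call a protocol *$\varepsilon$-correct* if the honest outputs are within total variation distance $\varepsilon$ of a shared uniform bit.

**Corollary 16.** *For every $\varepsilon>0$ there are $\varepsilon$-correct device protocols with quantum honest devices that achieve the following against all no-signalling adversaries:*

1. *weak coin flipping with bias at most $\varepsilon$;*
2. *strong coin flipping with bias at most $1/\sqrt2-1/2+\varepsilon$.*

*The constant in (2) is optimal.*

*Proof.* For every $\varepsilon>0$ there are finite quantum protocols for weak coin flipping with bias at most $\varepsilon/2$ [23, 5], and for strong coin flipping with bias at most $1/\sqrt2-1/2+\varepsilon/2$ [15]. Apply Theorem 15 with error $\varepsilon/2$.

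For optimality, take a device protocol with finite-dimensional quantum honest devices. It becomes a quantum protocol if Alice prepares the state of all devices and sends Bob his part. Every cheating strategy in this protocol is a no-signalling adversary in the sense of Definition 4.

Kitaev's bound (see [6]) states that the product of the two parties' optimal probabilities of forcing the output $1$ is at least the probability that two honest parties both output $1$. So one of them is at least $\sqrt{1/2-\varepsilon}$. ∎

### 5.2 Bit Commitment

Alice's input is a bit, which she commits to in a first phase and reveals in a second. Her cheating probability is the probability that Bob accepts a uniformly random bit that she is given only after the commit phase. Bob's cheating probability is the probability that he guesses a uniformly random committed bit before the reveal phase. Chailloux and Kerenidis [16] proved that, with trusted devices, the infimum over quantum protocols of the larger of these two probabilities is a constant $p^*\approx0.739$.

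**Corollary 17.** *For every $\varepsilon>0$ there is a device protocol for bit commitment with quantum honest devices in which honest parties succeed with probability at least $1-\varepsilon$, and both cheating probabilities against no-signalling adversaries are at most $p^*+\varepsilon$.*

*Proof.* Apply Theorem 15 with error $\varepsilon/2$ and $\Gamma=\{0,1\}$ to a protocol of [16] whose cheating probabilities are at most $p^*+\varepsilon/2$. The commit phase of $\Pi'$ consists of the sessions before the run and the commit rounds of the run.

Let $t$ be the last commit round. The bit given to a cheating Alice is the challenge $c_t$, and the guess of a cheating Bob is the answer $z_t$. Both cheating probabilities are thus determined by the outcome.

If Bob is also allowed to guess after an abort before the run, the bound still holds. Alice has not yet used her input at that point, so such a guess is correct with probability $1/2<p^*$. ∎

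The same argument applies to oblivious transfer, where the cheating probabilities are probabilities of guessing an honest party's input or output. Any bounds achieved by a finite quantum protocol are achieved, up to $\varepsilon$, against no-signalling adversaries.

### 5.3 Leader Election

For every $n$ and $\varepsilon>0$ there is a quantum protocol that elects one of $n$ parties uniformly, in which an honest party wins with probability at least $1/n-\varepsilon$ even if all the others collude [17, 4]. Theorem 15 gives the following.

**Corollary 18.** *For every $n$ and $\varepsilon>0$ there is a device protocol with quantum honest devices in which honest parties agree on a uniform leader up to error $\varepsilon$. Against any no-signalling coalition, an honest party accepts another party as the leader with probability at most $1-1/n+\varepsilon$.*

## 6 Conclusion

We have shown that, for finite protocols with classical inputs and outputs, security proved with trusted quantum devices can be based on no-signalling alone. The cost is an arbitrarily small error and the possibility of an abort before any input is used. This yields optimal coin flipping and answers the questions of [25, 3, 7] stated in the introduction.

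The result has three limitations. The compactness argument gives no bound on the number of tests. The noise tolerated in the honest devices is tiny and depends on the protocol. Finally, the guarantee concerns a single execution with a fixed referee alphabet, and we do not claim universal composability. Natural next steps are a compiler with polynomial overhead, a version that tolerates constant noise, and a decision on whether two devices per party suffice.

## A Appendix

### A.1 Proofs Concerning the Normal Form

*Proof of Lemma 6.* **The contexts.** Fix $i$, $x_i$ and $\tau$. The *steps* of party $i$ are the rounds in which it speaks, followed by its final measurement. Let there be $r$ steps.

By Stinespring dilation, step $k$ can be written as a unitary $U_k$ on $\mathcal H_i$, followed by a standard-basis measurement of a fresh register $O_k$ inside $A_i$ with values in $\Sigma$. The unitary performs the Pauli corrections for messages received since the previous step. It also performs the dilated instrument and, in a speaking round, the dilated Bell measurement.

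This unitary depends only on $x_i$ and the earlier posts, and it does not touch the spare registers. No later unitary acts on $O_k$, because later steps read that value from the board. Put

$$M_k^a=U_1^\dagger\cdots U_k^\dagger\;|a\rangle\langle a|_{O_k}\;U_k\cdots U_1 .$$

With $U=U_r\cdots U_1$, this equals $U^\dagger|a\rangle\langle a|_{O_k}U$. So the $M_k$ commute and form a context $C_i(x_i,\tau)$.

The POVM element for party $i$ making its posts in $\tau$ and then outputting $y_i$ is $Q_i(x_i,\tau,y_i)$. Since teleportation is exact, claim (1) follows.

**An assemblage gives an attack on the teleported protocol.** This is the standard steering argument [22], applied once at each outgoing position. For an operator $X$ on $B_{\rm out}$, put $|X\rangle\!\rangle=\sum_jX|j\rangle\otimes|j\rangle$. Then

$$(I\otimes Y^{\mathsf T})|X\rangle\!\rangle=|XY\rangle\!\rangle,$$

and the reduced operator of $|X\rangle\!\rangle$ on the first factor is $XX^\dagger$.

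Let the honest parties start with $\Omega_H$ and with the first factor of $|\sigma_\emptyset^{1/2}\rangle\!\rangle$. The adversary keeps the second factor. At an incoming position it does nothing. At an outgoing position after the prefix $\pi$, it applies the instrument with Kraus operators

$$\big(\sigma_\pi^{-1/2}\sigma_{\pi b}^{1/2}\big)^{\mathsf T}$$

and announces $b$. The inverse is taken on the support of $\sigma_\pi$. Since $\sum_b\sigma_{\pi b}=\sigma_\pi$, the corresponding POVM elements sum to the transposed support projector of $\sigma_\pi$. We complete the instrument arbitrarily on the orthogonal complement.

The Kraus operator for $b$ maps $|\sigma_\pi^{1/2}\rangle\!\rangle$ to $|\sigma_{\pi b}^{1/2}\rangle\!\rangle$. For a fixed view, the adversary's operators commute with those of the honest parties. So the probability of $(\tau,y,z)$ is the term for $\tau$ in claim (2).

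**This attack can be carried out against $\Pi$.** A quantum adversary against $\Pi$ prepares both factors of $|\sigma_\emptyset^{1/2}\rangle\!\rangle$ itself and runs the above attack internally. It relays the posts in $\Lambda$ and the exchanges with the referee. It handles the message of round $t$ as follows.

- If an honest party sends to a corrupt party, it receives the message. It performs the Bell measurement on the message and the appropriate block of $B_{\rm out}$, and uses the result as the key.
- If a corrupt party sends to an honest party, it takes the key announced by the attack. It applies the correction to the appropriate block of $B_{\rm out}$ and sends that block as the message.
- If both parties are honest, it samples a uniform key. This is correct because teleportation through $\Omega_H$ is exact, with a key that is uniform and independent of everything else.
- If both parties are corrupt, it does nothing further, since the honest parties ignore this key.

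The resulting outcome is the one in claim (2). ∎

### A.2 Proofs Concerning the Honest Devices

*Proof of Lemma 9.* Put $L=T+1$, and let $\beta>0$ be small. For $P\in\mathcal P$, let $V_P=I-2P$. This is a unitary with $V_P^2=I$.

**Labels.** Let $\mathcal L$ be a finite ordered subset of $U(d)$ such that every unitary is within $\beta/2$ of one of its elements. For $g\in U(d)$ and $M\in\mathcal M$, let $\ell_g(M)$ be the first $h\in\mathcal L$ such that

$$\|hM^ah^\dagger-gM^ag^\dagger\|\le\beta\quad\text{for all }a\in\Sigma .$$

Such an $h$ exists. The map $g\mapsto\ell_g$ is Borel and takes finitely many values. The label $\ell_g(M)$ depends on $g$ only through $gMg^\dagger$. Hence

$$\ell_{gV_P}(M)=\ell_g(M)\quad\text{for }M\in\mathcal M_P. \tag{1}$$

**A finite substitute for the group.** Partition $U(d)$ into finitely many Borel cells of diameter at most $\beta/2$, on each of which $\ell_g$ is constant. Discard the cells of Haar measure zero. Let $\mu_\alpha$ be the measure of cell $\alpha$, and let $\mu^P_{\alpha\alpha'}$ be the measure of $\{g\in\alpha:gV_P\in\alpha'\}$. The map $g\mapsto gV_P$ is a measure-preserving involution, so

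$$\mu^P_{\alpha\alpha'}=\mu^P_{\alpha'\alpha},\qquad\sum_{\alpha'}\mu^P_{\alpha\alpha'}=\mu_\alpha .$$

Regard these as homogeneous linear equations with integer coefficients, whose unknowns are those of the quantities that are nonzero. They have a strictly positive real solution. Rational solutions are dense in the solution space, so they also have a strictly positive integer solution $n_\alpha,n^P_{\alpha\alpha'}$. We put $n^P_{\alpha\alpha'}=0$ where $\mu^P_{\alpha\alpha'}=0$.

Let $K$ be an ordered set with $n_\alpha$ elements of type $\alpha$ for each cell $\alpha$. For each $k\in K$, choose a unitary $g_k$ in its cell and put $\ell_k=\ell_{g_k}$.

For each $P$, divide the elements of type $\alpha$ into groups $(\alpha,\alpha')$ of sizes $n^P_{\alpha\alpha'}$. Let $\iota_P$ be an involution of $K$ that exchanges group $(\alpha,\alpha')$ with group $(\alpha',\alpha)$ for $\alpha\ne\alpha'$, and that fixes the groups $(\alpha,\alpha)$ pointwise.

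If $k'=\iota_P(k)$, then some $g$ in the cell of $k$ has $gV_P$ in the cell of $k'$. By the diameter bound and (1),

$$\|g_{k'}-g_kV_P\|\le\beta,\qquad\ell_{k'}=\ell_k\ \text{ on }\mathcal M_P. \tag{2}$$

**The devices.** Define

$$\mathrm{Enc}\,\psi=|K|^{-1/2}\sum_{k\in K}|k\rangle\otimes|k\rangle\otimes g_k\psi .$$

The devices $\mathsf F$ and $\mathsf G$ act in the same way on their own factors.

- On input $*$, the device measures $k$ and returns $\ell_k$ with the sign $+1$.
- On input $P$, it first measures which orbit of $\iota_P$ its index lies in. It returns $\ell_k$ for the first element $k$ of that orbit. As its sign it returns the result of measuring the observable $|j\rangle\mapsto|\iota_P(j)\rangle$.

On input $(M,h)$, the device $\mathsf S$ performs the projective measurement $hMh^\dagger$ and keeps the projected state.

**Asking.** Let $q=(C,J)$ and $P=P_q$. When $\mathsf S$ is driven along $C$ with $\ell_k$, its Kraus operator $N_k^a$ for the string $a$ is a product of at most $L$ projectors. A telescoping sum gives

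$$\|N_k^a-g_kC^ag_k^\dagger\|\le L\beta. \tag{3}$$

The pulled-back POVM element for the answer yes is

$$\frac1{|K|}\sum_{k\in K}\sum_{a\in J}g_k^\dagger(N_k^a)^\dagger N_k^a\,g_k .$$

By (3), it is within $2L|\Sigma|^L\beta$ of $P$.

**Probing.** Both devices find the same orbit $o$. This orbit has probability $|o|/|K|$, independently of $\psi$. Let $k$ be its first element, let $k'=\iota_P(k)$, and put $D^\pm=(g_k\pm g_{k'})/2$. If $k\ne k'$, the state is now

$$\frac{|kk\rangle+|k'k'\rangle}{\sqrt2}\otimes D^+\psi\;+\;\frac{|kk\rangle-|k'k'\rangle}{\sqrt2}\otimes D^-\psi .$$

The two signs are equal on the first term and opposite on the second. So $D^+$ is applied to $\psi$ if the signs are equal, and $D^-$ is applied if they differ. This also holds if $k=k'$, where the signs are equal, $D^+=g_k$ and $D^-=0$. By (2),

$$\|D^--g_kP\|\le\beta/2,\qquad\|D^+-g_k(I-P)\|\le\beta/2. \tag{4}$$

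The pulled-back POVM element for the answer yes is an average of the operators $(D^-)^\dagger D^-$. It is therefore within $\beta$ of $P$.

**The tests.** In the label test, the index found by $\mathsf F$ lies in the orbit found by $\mathsf G$. By (2), this test never fails.

In the sign test, $\mathsf S$ is driven with $\ell_k$, where $k$ is the first element of the orbit. We have $C^aP=0$ for $a\notin J$, and $C^a(I-P)=0$ for $a\in J$. By (3) and (4),

$$\|N_k^aD^-\|\le(L+1)\beta\quad(a\notin J),\qquad\|N_k^aD^+\|\le(L+1)\beta\quad(a\in J).$$

So the sign test fails with probability at most $|\Sigma|^L(L+1)^2\beta^2$. For small enough $\beta$, all of these bounds are at most $\delta$. ∎

### A.3 Proofs Concerning Exact Tables

*Proof of Lemma 11.* We construct an assemblage and apply Lemma 6(2).

**Step 1: operators.** Choose projectors $R_1,\dots,R_{d^2}$ that form a basis of the Hermitian operators on $\mathbb C^d$. Write $P=\sum_\alpha\lambda_\alpha(P)R_\alpha$ with linear functionals $\lambda_\alpha$. By (T1) and Theorem 1, applied in one coordinate,

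$$w_\pi(\dots,P,\dots)=\sum_\alpha\lambda_\alpha(P)\,w_\pi(\dots,R_\alpha,\dots).$$

Applying this in each coordinate in turn shows that $w_\pi$ is the restriction of a multilinear form, as in [27]. So there is a unique Hermitian operator $W_\pi$ on $\bigotimes_{i\in H}\mathcal H_i$ with

$$w_\pi(\vec P)=\operatorname{tr}\Big(W_\pi\bigotimes_{i\in H}P_i\Big).$$

By the spectral theorem,

$$\operatorname{tr}\Big(W_\pi\bigotimes_{i\in H}X_i\Big)\ge0\quad\text{whenever all }X_i\ge0. \tag{5}$$

In particular, this expression is monotone in each $X_i$ when the other factors are positive semidefinite.

Products of projectors span all operators. So (T2) shows that $(W_\pi)$ is causal, and (T3) shows that $\operatorname{tr}W_\emptyset=1$. By (T2) and nonnegativity, $w_\pi\le w_\emptyset$. Hence the equations (T4) hold for every $\pi$.

Fix $\pi$ and write $W=W_\pi$. For an operator $R$ on some of the registers, let $W[R]$ be the partial trace of $W(I\otimes R)$ over those registers.

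**Step 2: ancillas.** Fix $i\in H$, and let $R$ be a product of operators $0\le R_j\le I$ for the other honest parties. By (5), $W[R]$ is positive semidefinite on $\mathcal H_i$. By monotonicity and (T4), its trace against $I-|0\rangle\langle0|_{A_i}$ is zero. So it is supported on the subspace where $A_i$ is in state $|0\rangle$. These operators $R$ span all operators on the other parties, and therefore

$$W=|0\rangle\langle0|_{A_i}\otimes\operatorname{tr}_{A_i}W .$$

**Step 3: links.** Fix an EPR pair between honest parties $i<j$. Let $R$ be a product, over all honest parties, of operators between $0$ and $I$ on the registers outside this pair. For a unit vector $\mathbf r\in\mathbb R^3$, let $\varphi_{\mathbf r}$ be the qubit projector with Bloch vector $\mathbf r$. Put

$$f(\mathbf r,\mathbf s)=\operatorname{tr}\big(W[R]\,(\varphi_{\mathbf r}\otimes\varphi_{\mathbf s}^{\mathsf T})\big)=\kappa+\mathbf u\cdot\mathbf r+\mathbf v\cdot\mathbf s+\mathbf r\cdot\Xi\,\mathbf s ,$$

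with real coefficients $\kappa$, $\mathbf u$, $\mathbf v$ and a real $3\times3$ matrix $\Xi$.

By (5), $f\ge0$. By monotonicity and (T4), $f(\pm\mathbf e_k,\mp\mathbf e_k)=0$ for $k=1,2,3$. These six equations give $\Xi_{kk}=\kappa$ and $\mathbf u=\mathbf v$.

The affine function $\mathbf r\mapsto f(\mathbf r,\mp\mathbf e_k)$ attains its minimum on the unit sphere at $\pm\mathbf e_k$. So its gradient $\mathbf u\mp\Xi\mathbf e_k$ is a multiple of $\mathbf e_k$, for both signs. Hence $\mathbf u$ and $\Xi\mathbf e_k$ are multiples of $\mathbf e_k$, for every $k$. It follows that $\mathbf u=\mathbf v=0$ and $\Xi=\kappa I$.

Thus $f=\kappa(1+\mathbf r\cdot\mathbf s)$. Since $\operatorname{tr}(\Phi(\varphi_{\mathbf r}\otimes\varphi_{\mathbf s}^{\mathsf T}))=(1+\mathbf r\cdot\mathbf s)/4$, we get $W[R]=4\kappa\Phi$. The operators $R$ again span all operators on the remaining registers. So $W$ is the tensor product of $\Phi$ on this pair and its partial trace over this pair.

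**Step 4: the assemblage.** Let $\sigma_\pi$ be the partial trace of $W_\pi$ onto $B_{\rm out}$. The family $(\sigma_\pi)$ is causal, and $\operatorname{tr}\sigma_\emptyset=1$.

By Steps 2 and 3, $W_\pi$ is a tensor product of three factors: the state $\Omega_H$, the spare EPR pairs between honest parties, and an operator on the links to corrupt parties. Tracing out the spare registers of the last factor gives $\sigma_\pi$. The projectors $Q_i$ act trivially on all spare registers. So $p_w$ is given by the formula in Lemma 6(2).

It remains to show that $\sigma_\pi\ge0$. Fix $i_0\in H$ and a unit vector $\xi$ in $B_{\rm out}$. For $i\in H$, let $B_i=\bigotimes_{j\notin H}B_{ij}$. These registers have a common dimension $D$ and consist of at most $nmT$ qubits each.

For each honest $i\ne i_0$, choose a part $Z_i$ of the spare register $B'_{ii_0}$ of dimension $D$. Let $Z_i'$ be the corresponding part of $B'_{i_0i}$. Define projectors as follows.

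- For $i\ne i_0$, let $P_i$ project $B_iZ_i$ onto the standard maximally entangled state.
- Let $P_{i_0}$ be $|\xi\rangle\langle\xi|$, acting on $B_{i_0}$ and on the registers $Z_i'$ in place of the $B_i$.

Each of these projectors acts on one party. In $W_\pi$, each pair $Z_iZ_i'$ is maximally entangled. So the projector $P_i$ teleports $B_i$ to $Z_i'$ with weight $D^{-2}$. This identity is linear in $\sigma_\pi$, so it holds for every Hermitian $\sigma_\pi$. Therefore

$$0\le w_\pi(\vec P)=D^{-2(|H|-1)}\,\langle\xi|\sigma_\pi|\xi\rangle .$$

Since $\xi$ was arbitrary, $\sigma_\pi\ge0$. Thus $\sigma$ is an assemblage, and $p_w\in\mathcal Q_H$ by Lemma 6(2). ∎
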